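\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\LT}{L_{T(2)}}

\begin{document}

\title{The $v_2$-periodic homotopy groups of $V(1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $p\geq 5$ we compute $v_2^{-1}\pi_*V(1)$ in every degree. It surjects onto the homotopy of the $K(2)$-localization. The kernel is infinite in $5p-5$ explicit residue classes modulo $2p^2-2$ and zero in all others. The computation takes place in the topological Hochschild homology of the Adams summand $\ell$, with coefficients twisted by an Adams operation.
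\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation}
The topological Hochschild homology of the Adams summand $\ell$ was computed modulo $p$ by McClure and Staffeldt \cite{McSt} and integrally by Angeltveit, Hill and Lawson \cite{AHL}, in both cases with algebraic $K$-theory in view. The attraction of $K(\ell)$ is that it produces phenomena of chromatic height two from a ring of height one, as Ausoni and Rognes confirmed \cite{AuRo}. By bringing Adams operations into such calculations, Burklund, Hahn, Levy and Schlank disproved the telescope conjecture at all heights $n\geq 2$ \cite{BHLS}.

Their theorem shows that the telescopic homotopy groups differ from the $K(n)$-local ones, but it does not compute them. The basic case is the Smith--Toda complex $V(1)$. Its height one analogue, the $v_1$-periodic homotopy of the Moore spectrum, was determined by Miller \cite{Mi81}. The homotopy of $L_{K(2)}V(1)$ has long been known, and has rank twelve over $\F_p[v_2^{\pm1}]$ \cite[\S6.3]{Ra86}. For $v_2^{-1}\pi_*V(1)$ itself, the localized Adams spectral sequence has led only to conjectures \cite{Ra95,MRS}.

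In this paper we compute these groups for $p\geq 5$. We express the difference between the two localizations through $\THH(\ell)$ with twisted coefficients, and then determine enough of a $v_2$-Bockstein spectral sequence to read off every degree.

The closest earlier work is \cite{BHLS}, from which we take the idea of twisting by Adams operations, and the recent report \cite{JS}. The latter proves that $K(2)$-localization is cyclotomic completion, a result we use in an essential way. It also mentions forthcoming work of Devalapurkar, Heuts and Schlank on a chromatic Beilinson fiber square. Our Proposition~\ref{prop:split} is a statement of that kind, and its proof follows ideas of Kuhn \cite{Ku06} and Heuts \cite{He21}. The spectral sequence methods are those of B\"okstedt and Madsen \cite{BM}, Tsalidis \cite{Ts98} and \cite{AuRo}. Lee and Levy \cite{LL} made related calculations for the image of $J$.

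\subsection{Organization}
Section~\ref{sec:prelim} lists the results we import and states the main theorems. Section~\ref{sec:fiber} reduces the problem to a spectrum $M$ built from twisted $\THH(\ell)$. In Section~\ref{sec:SS} we run the homotopy fixed point and Tate spectral sequences that compute $M$ modulo $v_2$. Section~\ref{sec:Bock} finds the $v_2$-periodic families in $M$. One class remains, and Section~\ref{sec:bottom} shows that it is $v_2$-torsion and finishes the proof.

\section{Preliminary Remarks and Statement of Results}\label{sec:prelim}

\subsection{Preliminaries}
Fix $p\geq5$. The spectra $\ell$, $\THH$ and $\TC$ are $p$-completed, and $\psi$ is the Adams operation $\psi^{1+p}$, an $E_\infty$ automorphism of $\ell$. We write $V=V(1)$ and $V_*X=\pi_*(V\otimes X)$. The spectrum $V$ is a homotopy commutative and associative ring, and it acts on the cofiber $V(2)$ of $v_2\in\pi_{2p^2-2}V$. As in \cite{AHL}, $\doteq$ means equality up to a unit.

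Put $\cK=\LT K$ and $G_m=\Z/p^m$. Tensor products and colimits of $T(2)$-local or $K(1)$-local spectra are localized. Let $L$ be the periodic Adams summand, on which $\psi$ generates an action of $\Z_p$. Set
\[
R_m=L^{hp^m\Z_p},\qquad W_m=\Sph_{T(2)}[\omega^{(2)}_{p^{m+1}}]^{h\F_p^\times},\qquad W=\colim W_m .
\]
Thus $R_m$ and $W_m$ are the cyclotomic $G_m$-Galois extensions of $R_0=\Sph_{K(1)}$ and $W_0=\Sph_{T(2)}$. Both are faithful. We use the following results.

\begin{enumerate}
\item[(A)] A $T(1)\oplus T(2)$-equivalence of rings induces an equivalence on $\cK$. For connective rings, $\cK\simeq\LT\TC$ \cite{LMMT}.

\item[(B)] For a $K(1)$-local $R_0$-algebra $\Lambda$ we have $\cK(\Lambda)\simeq\cK(R_m\otimes\Lambda)^{hG_m}$. This is descent for finite $p$-groups \cite{CMNN}, applied to compact $K(1)$-local modules. Moreover $\cK(R_m)\simeq\cK(R_0)\otimes W_m$, compatibly with $m$ and with the group actions \cite{BMCSY}.

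\item[(C)] The cyclotomic completion of $\Sph_{T(2)}$ is $W^{h\Z}$ \cite[Proposition 6.19]{BCSY}, and cyclotomic completion of $T(2)$-local spectra is $K(2)$-localization \cite{JS}.

\item[(D)] Tate constructions for finite groups vanish $T(2)$-locally \cite{Ku04}. There is a natural map of augmented $E_\infty$-rings $\LT\Sym H\to\LT\Sigma^\infty_+\Omega^\infty H$. It is an equivalence if $H$ is torsion, $T(1)$-acyclic and $d$-connected, for a fixed large $d$ \cite{Ku06}.

\item[(E)] We have $V_*\THH(\ell)=E(\lambda_1,\lambda_2)\otimes\F_p[\mu]$, with $|\lambda_i|=2p^i-1$ and $|\mu|=2p^2$ \cite{McSt}. On $V$-homotopy, the Frobenius $\THH(\ell)\to\THH(\ell)^{tC_p}$ is the localization at $\mu$ \cite{AuRo}.

\item[(F)] Suppose that a differential in a Tate spectral sequence starts in negative filtration and hits a nonzero class $x$ of filtration $\geq0$. Then $x$ survives in the homotopy fixed point spectral sequence and detects a nonzero element in the kernel of $\can\colon Y^{hG}\to Y^{tG}$ \cite[Theorem 2.15]{BM}.
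\end{enumerate}

\subsection{Method and Main Results}
Let $\mathcal S\subset\Z/(2p^2-2)$ consist of the $5p-5$ residues
\[
-1,\,0,\,1,\dots,2p-1\qquad\text{and}\qquad 2pa-3,\ 2pa-2,\ 2pa-1\quad(2\leq a\leq p-1).
\]

\begin{theorem}\label{thm:main}
For $p\geq5$,
\[
v_2^{-1}\pi_jV(1)\cong
\begin{cases}
\bigoplus_{\mathbb N}\F_p & j\in\mathcal S,\\
\F_p & j\equiv-3,-4 \pmod{2p^2-2},\\
0 & \text{otherwise.}
\end{cases}
\]
\end{theorem}

\begin{theorem}\label{thm:onto}
The map $v_2^{-1}\pi_jV(1)\to\pi_jL_{K(2)}V(1)$ is surjective for every $j$. Its kernel is infinite for $j\in\mathcal S$ and zero otherwise.
\end{theorem}

For example, at $p=5$ the period is $48$. The groups are infinite in degrees $-1$ to $9$, $17$ to $19$, $27$ to $29$ and $37$ to $39$. They are $\F_5$ in degrees $44$ and $45$, and zero in the remaining $26$ degrees.

To describe the method, let $R$ be a connective ring and $P$ a connective bimodule. The tensor algebra $T(R,P)$ satisfies
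\[
\THH(T(R,P))\simeq\THH(R)\oplus\bigoplus_{w\geq1}\Ind_{C_w}^{S^1}\THH(R;P^{\otimes_Rw}),
\]
and the Frobenius multiplies the weight $w$ by $p$ (see \cite{KMN}). The weights $1,p,p^2,\dots$ therefore form a natural cyclotomic summand $X(R,P)$. Put
\[
M(R,P)=\Sigma^{-1}\TC(X(R,P)).
\]
For an automorphism $g$ of $R$, we write $(R,g)$ for the pair in which $P=R_g$ is $R$ with one action twisted by $g$. Our main object is $M=M(\ell,\psi)$.

\begin{theorem}\label{thm:LES}
There is a long exact sequence
\[
\cdots\to v_2^{-1}V_jM\to v_2^{-1}\pi_jV\to\pi_jL_{K(2)}V\to v_2^{-1}V_{j-1}M\to\cdots
\]
in which the middle map is the localization map.
\end{theorem}

\begin{theorem}\label{thm:M}
The group $v_2^{-1}V_jM$ has countably infinite dimension for $j\in\mathcal S$, and vanishes otherwise.
\end{theorem}

\section{The fiber of the localization map}\label{sec:fiber}
In this section we prove Theorem~\ref{thm:LES}. Write $\hat M(R,P)=\LT M(R,P)$. By (A), this is a natural retract of $\Sigma^{-1}\cK(T(R,P))$. Hence it commutes with filtered colimits and inverts $T(1)\oplus T(2)$-equivalences of pairs.

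By a \emph{tower} we mean $T(2)$-local spectra $Z_m$ with $G_m$-actions, together with $G_{m+1}$-equivariant maps $Z_m\to Z_{m+1}$. Define
\[
\chi_m(Z_m)=(W_m\otimes Z_m)^{hG_m},\qquad \chi(Z)=\colim_m\chi_m(Z_m).
\]
By (D), $\chi$ preserves colimits. It kills any tower that is eventually zero.

Let $\Sph^{G_m}$ be the ring of functions on $G_m$, and let $\sigma$ be translation by $1$. The group $G_m$ acts on the pair $(\Sph^{G_m},\sigma)$ by translation, and pulling back functions relates these pairs as $m$ grows.

\subsection{Galois descent}
Put $r_m=\tau_{\geq0}R_m$.

\begin{lemma}\label{lem:descent}
We have $\hat M(\ell,\psi)\simeq\chi\big(\hat M(r_0\otimes\Sph^{G_\bullet},\sigma)\big)$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a $K(1)$-local $R_0$-algebra. By (B), the natural map
\[
W_m\otimes\cK(\Lambda)\simeq\cK(R_m)\otimes_{\cK(R_0)}\cK(\Lambda)\to\cK(R_m\otimes\Lambda)
\]
is an equivalence on $G_m$-fixed points. It is a map of semilinear modules over a faithful Galois extension, so it is an equivalence.

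Now suppose that $G_m$ acts on $\Lambda$, and put $\Lambda'=(R_m\otimes\Lambda)^{hG_m}$. Then $R_m\otimes\Lambda'\simeq R_m\otimes\Lambda$, with the diagonal action on the right. A second use of (B) gives $\cK(\Lambda')\simeq\chi_m\cK(\Lambda)$.

Take $\Lambda=L_{K(1)}T(\Sph^{G_m},\sigma)$, so that $\Lambda'=L_{K(1)}T(R_m,\psi)$. The equivalence just obtained comes from the maps of pairs
\[
(r_m,\psi)\to(r_m\otimes\Sph^{G_m},\sigma)\leftarrow(r_0\otimes\Sph^{G_m},\sigma)
\]
and from multiplication by $\TC(r_m)$. These preserve weights, so
\[
\hat M(r_m,\psi)\simeq\chi_m\hat M(r_0\otimes\Sph^{G_m},\sigma),
\]
naturally in $m$. Finally, $\colim r_m\to\ell$ is a $\psi$-equivariant $T(1)$-equivalence between $T(2)$-acyclic rings.
\end{proof}

\subsection{Passing to the sphere}
Write $T(Z)$ for the free associative ring on a spectrum $Z$.

\begin{prop}\label{prop:split}
Let $\Lambda$ be a connective ring, and let $Z$ be torsion, $T(1)$-acyclic and $d$-connected. Then, naturally in $\Lambda$,
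\[
\cK(\Lambda\otimes T(Z))\simeq\cK(\Lambda)\oplus\bigoplus_{q\geq1}\LT\Sigma\big(\THH(\Lambda)\otimes Z^{\otimes q}\big)_{hC_q}.
\]
\end{prop}

\begin{proof}
Put $P=\Lambda\otimes Z$, and let $\Lambda'=\Lambda\oplus\Sigma^{-1}P$ be the trivial square-zero extension. Relative to $\Lambda$, the $K$-theory of $\Lambda\otimes T(Z)=T(\Lambda,P)$ is the suspension of that of $\Lambda'$ \cite{LT}.

For a finitely generated projective $\Lambda$-module $Q$, put $H(Q)=\hom_\Lambda(Q,Q\otimes_\Lambda P)$. The space $\mathcal P$ of finitely generated projective $\Lambda'$-modules is $\colim_Q\Omega^\infty H(Q)$. Its direct sum operation is induced by the linear maps $H(Q)\oplus H(Q')\to H(Q\oplus Q')$; compare \cite{DM}. Each $H(Q)$ satisfies the hypotheses of (D), so
\[
\LT\Sigma^\infty_+\mathcal P\simeq\colim_Q\LT\Sym H(Q)
\]
as augmented $E_\infty$-rings. The right side is graded by symmetric powers, and its part of degree $q$ is a $q$-homogeneous functor of $Z$.

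The group completion of an $E_\infty$-monoid is the spectrum of derived indecomposables of its monoid ring, since both corepresent $E_\infty$-maps to $\Omega^\infty(-)$. Indecomposables are computed by a bar construction, and colimits of $q$-homogeneous functors are $q$-homogeneous. So $\cK(\Lambda')$ inherits a grading with the same property. Thus $Z\mapsto\cK(\Lambda\otimes T(Z))$ is naturally the direct sum of its Goodwillie layers.

To identify the layers, filter $\TC(\Lambda\otimes T(Z))$ by weight. The $q$th quotient is $\Sigma(\THH(\Lambda)\otimes Z^{\otimes q})_{hC_q}$, up to $p$-completion. If $Z$ is $n$-connective, the part of weight $>q$ is $((q+1)n-1)$-connective. So this filtration is the Taylor tower, and $\LT$ commutes with the formation of layers.
\end{proof}

\begin{lemma}\label{lem:sphere}
We have $\chi\big(\hat M(\Sph^{G_\bullet},\sigma)\big)\simeq\chi\big(\hat M(r_0\otimes\Sph^{G_\bullet},\sigma)\big)$.
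\end{lemma}

\begin{proof}
Let $J$ be the $d$-connected cover of the fiber of $\Sph_{(p)}\to L_1^f\Sph$. It is torsion and $T(1)$-acyclic, and it comes with a $T(2)$-equivalence $J\to\Sph$, after $p$-localization. Let $r$ be the pushout of associative rings $\Sph\leftarrow T(J)\to\Sph$, along this map and the zero map.

Then $\Sph\to r$ is a $T(1)$-equivalence and $r$ is $T(2)$-acyclic. Every map $J\to r_0$ is null, so there is a ring map $r\to r_0$. It is a $T(1)\oplus T(2)$-equivalence, and so we may replace $r_0$ by $r$.

The bar construction presents $r$ as the realization of a simplicial ring with terms $T(J^{\oplus j})$. Modulo $p$, $\TC$ commutes with realizations of connective rings \cite{CMM}. It therefore suffices to show, for $Z=J^{\oplus j}$, that $\chi$ kills the cofiber of
\[
\hat M(\Sph^{G_\bullet},\sigma)\to\hat M(T(Z)\otimes\Sph^{G_\bullet},\sigma).
\]
Apply Proposition~\ref{prop:split} to $\Lambda=T(\Sph^{G_m},\sigma)$ and to its subring $\Sph^{G_m}$. It shows that this cofiber is a retract of a direct sum of towers
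\[
\LT\big(X_{\bullet}(w)\otimes Z^{\otimes q}\big)_{hC_q},\qquad w,q\geq1,
\]
where $X_m(w)$ is the weight $w$ part of $\THH(T(\Sph^{G_m},\sigma))$. Now $\THH(\Sph^{G_m};\sigma^w)$ is the ring of functions on the fixed points of $\sigma^w$. It vanishes unless $p^m$ divides $w$. So each of these towers is eventually zero.
\end{proof}

\subsection{The cyclic quivers}

\begin{proof}[Proof of Theorem~\ref{thm:LES}]
By the two lemmas we must compute $V_*\chi\big(\hat M(\Sph^{G_\bullet},\sigma)\big)$. Fix $m$. We have
\[
X(\Sph^{G_m},\sigma)=\bigoplus_{k\geq m}\Ind_{C_{p^k}}^{S^1}\Sph^{G_m},
\]
where $C_{p^k}$ acts by translation through its quotient $G_m$.

The subgroup $C_p\subset C_{p^{k+1}}$ acts trivially on $\Sph^{G_m}$, and the Frobenius is induced by the canonical map $\Sph^{G_m}\to(\Sph^{G_m})^{tC_p}$. Indeed, it is an $E_\infty$-map whose target is $(\Sph_p^\wedge)^{G_m}$ by the Segal conjecture. Such a map is determined, up to contractible choice, by its effect on idempotents. The Frobenius therefore has a canonical lift to $C_p$-homotopy fixed points. This lift is an equivalence on underlying spectra, and on $S^1$-fixed points it is the inflation map $\iota$ along $C_{p^{k+1}}\to C_{p^k}$.

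By \cite[Proposition IV.3.4]{NS} we obtain a $p$-adic fiber sequence
\[
M(\Sph^{G_m},\sigma)\xrightarrow{\ \mathrm{pr}\ }\bigoplus_{k\geq m}(\Sph^{G_m})_{hC_{p^k}}\longrightarrow(\Sph^{G_m})^{h\Z}.
\]
The second map is the norm followed by restriction along $\Z\to C_{p^k}$. Apply $V_*\chi_m\LT$. By (D), the $k$th summand becomes $a_{m,k}=V_*W_m^{hC_{p^k}}$, and the third term becomes $V_*W_m^{h\Z}$.

The map $\mathrm{pr}$ is not compatible with increasing $m$, so we change coordinates. Projection from $\TC$ to the $S^1$-fixed points of the weight $p^k$ part gives maps $g_k$ to $a_{m,k}$. These are compatible with increasing $m$. By the construction of the fiber sequence, $\mathrm{pr}_k=\pm(g_k-\iota g_{k-1})$, where $g_{m-1}=0$.

Let $\Gamma_m$ be the group of sequences $(y_k\in a_{m,k})_{k\geq m}$ with $y_k=\iota y_{k-1}$ for almost all $k$. The long exact sequence becomes
\[
V_{*+1}W_m^{h\Z}\xrightarrow{\ \partial\ }V_*\chi_m\hat M(\Sph^{G_m},\sigma)\xrightarrow{\ g\ }\Gamma_m\longrightarrow V_*W_m^{h\Z}.
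\]
The last map is the restriction of $y_k$, for any large $k$. It and $g$ commute with the transitions from $m$ to $m+1$. So does $\partial$: it factors through the part of weight $\geq p^{m+1}$, and on that part the transition map preserves the Frobenius lifts.

The transition $\Gamma_m\to\Gamma_{m+1}$ discards $y_m$. Hence
\[
\colim_m\Gamma_m=\colim_{m\leq k}a_{m,k}=\colim_m a_{m,m}=V_*\Sph_{T(2)}=v_2^{-1}\pi_*V.
\]
The third term has colimit $V_*W^{h\Z}$, and the map between them is the unit. Now apply (C).
\end{proof}

\section{The spectral sequences}\label{sec:SS}

\subsection{Twisted coefficients}
Let $Y_k=\THH(\ell;\ell_\psi^{\otimes p^k})$. This is an $E_\infty$-ring with an action of $C_{p^k}$, and its underlying ring is $\ell\otimes_{\ell\otimes\ell}\ell_{\psi^{p^k}}$. The Frobenius of $X(\ell,\psi)$ is induced by $C_{p^k}$-equivariant ring maps $\varphi\colon Y_k\to Y_{k+1}^{tC_p}$.

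\begin{lemma}\label{lem:Segal}
For all $k\geq0$, $V_*Y_k=E(\lambda_1,\lambda_2)\otimes\F_p[\mu]$, and $\varphi$ identifies $V_*Y_{k+1}^{tC_p}$ with $\mu^{-1}V_*Y_k$.
\end{lemma}

\begin{proof}
The map $\THH(\ell;N)\to\THH(\ell;N^{\otimes p})^{tC_p}$ is a monoidal transformation between exact, lax monoidal functors of the $\ell\otimes\ell$-module $N$. Both functors commute with $V\otimes-$. For any automorphism $g$, the ring $V\otimes\ell_g$ is $H\F_p$ with its unique bimodule structure. So the map on $V$-homotopy is independent of $g$, and (E) applies.
\end{proof}

Put $A_k=Y_k^{hC_{p^k}}$ and $B_k=Y_k^{tC_{p^k}}$, so that $B_0=0$. By \cite[Lemma II.4.1]{NS}, $B_{k+1}\simeq(Y_{k+1}^{tC_p})^{hC_{p^k}}$ after $p$-completion. We thus have maps
\[
\can\colon A_k\to B_k,\qquad\varphi\colon A_k\to B_{k+1}.
\]
Write $\bar A_{k,D}=V(2)_DA_k$ and $\bar B_{k,D}=V(2)_DB_k$.

For $k\geq1$, the homotopy fixed point spectral sequence for $V_*A_k$ has
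\[
E_2=E(u,\lambda_1,\lambda_2)\otimes\F_p[t,\mu].
\]
Here $u$ and $t$ have filtrations $1$ and $2$, and degrees $-1$ and $-2$. The group acts trivially on $V_*Y_k$, which has dimension at most one in each degree. Inverting $t$ gives the Tate spectral sequence for $V_*B_k$. Inverting $\mu$ gives the homotopy fixed point spectral sequence for $V_*B_{k+1}$, which we call the \emph{$\mu$-inverted} one.

The \emph{internal degree} of a class is its degree in $V_*Y_k$. A differential $d_r$ raises it by $r-1$.

The spectral sequences with $V(2)$ coefficients are modules over these. We have $V(2)_*Y_k=V_*Y_k\{1,\varepsilon\}$, where $\varepsilon$ is the image of the generator of $V(2)_{2p^2-1}\ell$. A generator of $C_{p^k}$ acts on the image of $\ell$ through $\psi^{\pm1}$, so it fixes $\varepsilon$.

\subsection{The first differentials}

\begin{lemma}\label{lem:first}
Let $k\geq1$. After rescaling $\lambda_1$ and $\mu$, the following hold.
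\begin{enumerate}
\item[(a)] With $V(2)$ coefficients, $d_2\varepsilon=t\mu$. With $V$ coefficients, $t\mu$ detects $v_2$.
\item[(b)] With $V$ coefficients, $d_r=0$ for $r<2p$. Moreover $d_{2p}t=t^{p+1}\lambda_1$, $d_{2p}u=d_{2p}\lambda_1=0$, and $d_{2p}\lambda_2=\beta t^p\lambda_1\lambda_2$ for some $\beta\in\F_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
By internal degree, the only possible differentials on generators shorter than $d_{2p}$ are $d_2\lambda_2\doteq t\mu$ and $d_{2p-1}\mu\doteq ut^{p-1}\lambda_1\lambda_2$.

Suppose the first occurred. It would also occur for the subgroup $C_p$, whose Tate $E_3$-term would be $E(u,\lambda_1)\otimes\F_p[t^{\pm1}]$. Then $t^p$ would survive. But $V_{-2p}Y_k^{tC_p}=0$ by Lemma~\ref{lem:Segal}. So $d_2\lambda_2=0$.

The map of pairs $(\ell,\psi)\to(\F_p,\mathrm{id})$ gives an equivariant map $Y_k\to\THH(\F_p)$. The image of $\varepsilon$ is the generator of $V(2)_{2p^2-1}H\F_p$. It supports a nonzero $d_2$, because the circle operator sends $\bar\tau_2$ to a nonzero class in the homology of $\THH(\F_p)$; compare \cite[\S4]{AuRo}. Hence $d_2\varepsilon\doteq t\mu$.

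The class $\varepsilon$ is a null-homotopy of $v_2$. It extends over the $1$-skeleton of $BC_{p^k}$, and no class $\varepsilon+c\lambda_2$ extends over the $2$-skeleton. So $v_2$ has filtration exactly $2$, which proves (a). In particular $t\mu$ is an infinite cycle, and this rules out $d_{2p-1}\mu$.

Finally, use $(\ell,\psi)\to(\Z_p,\mathrm{id})$. With $V$ coefficients, the Tate spectral sequence of $\THH(\Z_p)$ has $E_3=E(u,\lambda_1)\otimes\F_p[t^{\pm1}]$, with $d_{2p}t\doteq t^{p+1}\lambda_1$ and $d_{2p}u=0$ \cite{BM}. By naturality $d_{2p}t\neq0$ for $Y_k$, so the comparison map is injective in internal degree $2p-1$. This gives the formulas for $t$ and $u$. Those for $\lambda_1$ and $\lambda_2$ hold for degree reasons.
\end{proof}

\begin{lemma}\label{lem:B}
For $k\geq1$, the dimension of $\bar B_{k,D}$ is given by the table
\[
\begin{array}{c|cccccc}
D\bmod 2p^2 & -2 & -1 & 0 & 2p-3 & 2p-2 & 2p-1\\ \hline
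\dim & 1 & 2 & 1 & 1 & 2 & 1
\end{array}
\]
and is zero in all other degrees. The map $\varphi\colon\bar A_k\to\bar B_{k+1}$ kills every class of filtration at least $2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Segal}, $\bar B_1=E(\varepsilon,\lambda_1,\lambda_2)\otimes\F_p[\mu^{\pm1}]$. For $k\geq1$, the $\mu$-inverted spectral sequence for $\bar B_{k+1}$ has $E_3=E(u,\lambda_1,\lambda_2)\otimes\F_p[\mu^{\pm1}]$, by Lemma~\ref{lem:first}(a). This lies in filtrations $0$ and $1$, so the spectral sequence collapses.
\end{proof}

With $V(2)$ coefficients, the $E_3$-terms for $\bar A_k$ and $\bar B_k$ are
\[
E(u,\lambda_1,\lambda_2)\otimes\F_p[t,\mu]/(t\mu)\qquad\text{and}\qquad E(u,\lambda_1,\lambda_2)\otimes\F_p[t^{\pm1}].
\]
Their differentials through $d_{2p}$ are induced from Lemma~\ref{lem:first}(b). Call a monomial without $\mu$ \emph{upper} if it contains $\lambda_2$, and \emph{lower} otherwise. By internal degree, every longer differential goes from a lower class to an upper class.

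\begin{lemma}\label{lem:A}
We have $\beta=0$. For $k\geq1$, the $E_{2p+1}$-term for $\bar B_k$ is $E(u,\lambda_1,\lambda_2)\otimes\F_p[t^{\pm p}]$. The one for $\bar A_k$ is
\[
E(u,\lambda_1,\lambda_2)\{t^{pc},\ \mu^{c+1}: c\geq0\}\ \oplus\ E(u,\lambda_2)\{t^a\lambda_1: 0<a<p\},
\]
and in it every upper class of degree at least $2p-1$ survives.
\end{lemma}

\begin{proof}
In the Tate spectral sequence, the lower classes that survive $d_{2p}$ have degrees $0$, $-1$ or $-2$ modulo $2p$. Among the upper ones are $t^a\lambda_2$ and $t^au\lambda_1\lambda_2$ with $a\equiv-\beta$ modulo $p$. Their degrees are $2\beta-1$ and $2\beta-3$ modulo $2p$.

Each of these two classes is either hit by a lower class or nonzero in $\bar B_k$. Its degree is odd, so by Lemma~\ref{lem:B} it is $-1$ or $-3$ modulo $2p$ in either case. This forces $\beta=0$, and the $E_{2p+1}$-terms follow.

In the homotopy fixed point spectral sequence, lower classes have degree at most $2p-1$. So they cannot hit a class of degree at least $2p-1$.
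\end{proof}

\begin{prop}\label{prop:LES2}
There is a long exact sequence
\[
\cdots\to V(2)_DM\to\bigoplus_{k\geq0}\bar A_{k,D}\xrightarrow{\ \can-\varphi\ }\bigoplus_{k\geq1}\bar B_{k,D}\xrightarrow{\ \delta\ }V(2)_{D-1}M\to\cdots.
\]
\end{prop}

\begin{proof}
Put $X=X(\ell,\psi)=\bigoplus_k\Ind Y_k$. By \cite{NS}, $M$ is the fiber of
\[
\can-\varphi\colon\Sigma^{-1}X^{hS^1}\to\Sigma^{-1}X^{tS^1}.
\]
The $k$th summand contributes $A_k$ and $B_k$. We must show that the two constructions commute with this direct sum, after tensoring with $V(2)$.

Fixed points over a finite skeleton of $BS^1$ commute with sums. In each degree, the $E_3$-term for $\bar A_k$ lies in a finite range of filtrations that does not depend on $k$. So the limit over skeleta also commutes with the sum. Homotopy orbits always commute with sums, and hence the Tate construction does too.
\end{proof}

In particular, each $V(2)_DM$ has countable dimension.

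\section{The $v_2$-Bockstein spectral sequence}\label{sec:Bock}
We now pass from $V(2)_*M$ to $V_*M$. The spectrum $M$ is $(-2)$-connective, so
\begin{equation}\label{eq:low}
V_DM\cong V(2)_DM\qquad\text{for }D\leq2p^2-5.
\end{equation}

\subsection{The ends of the range}

\begin{lemma}\label{lem:top}
Multiplication by $v_2$ on $V_DM$ is injective for $D\geq2p-2$, and maps onto $V_{D+2p^2-2}M$ for $D\geq2p-1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Segal}, the fiber of $Y_k\to Y_{k+1}^{tC_p}$ has no $V$-homotopy above degree $2p-3$. So it has no $V(2)$-homotopy above degree $N=2p^2+2p-4$, and neither do its homotopy fixed points.

Thus $\varphi\colon\bar A_{k,D}\to\bar B_{k+1,D}$ is injective for $D>N$ and surjective for $D>N+1$. The same holds for $\can-\varphi$ on the direct sums, by induction on the largest $k$ that occurs. Hence $V(2)_DM=0$ for $D>N$, which is the assertion.
\end{proof}

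\begin{lemma}\label{lem:low}
We have $V_{-1}M=0$ and $V_{-2}M\cong\F_p$. The latter group is generated by $\delta(w)$, for any $k\geq1$ and any $w\in\bar B_{k+1,-1}$ that is detected by $u$ in the $\mu$-inverted spectral sequence.
\end{lemma}

\begin{proof}
Homotopy orbits of $Y_k$ are connective, so $\can$ is bijective in negative degrees. Hence $\can-\varphi$ is injective there, as one sees from the smallest $k$ that occurs. In degree $0$, $\bar B_{k+1,0}$ is spanned by $\varphi(1)$, so $\can-\varphi$ is surjective. Thus $V_{-1}M=0$, and
\[
V_{-2}M=\colim_k\big(\bar B_{k,-1},\ \varphi\circ\can^{-1}\big).
\]

A class $x\in\bar A_{k,-1}$ has filtration at least $1$, and its term of filtration $1$ is $cu$ for some $c\in\F_p$. By Lemma~\ref{lem:B}, $\varphi(x)$ depends only on $c$. So the transition maps have rank at most one.

The Postnikov map $V(2)\otimes Y_k\to H\F_p$ induces
\[
e_k\colon\bar B_{k,-1}\to\hat H^1(C_{p^k};\F_p)=\F_p,
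\]
and $e_k(\can x)=c$. Inflation is an isomorphism on $H^1$, so $e_{k+1}$ is nonzero on a class detected by $u$ in the $\mu$-inverted spectral sequence. After normalization we therefore have $e_{k+1}(\varphi x)=c$. The $e_k$ define a functional on the colimit that is nonzero on $w$.
\end{proof}

\subsection{The infinite families}
Call $x\in\bar A_k$ \emph{small} if it has filtration at least $2$ and $\can x=0$. Then $\varphi x=0$ by Lemma~\ref{lem:B}. So $x$ lifts to a class in $V(2)_*M$ whose only nonzero component is $x$. If nonzero small classes of degree $D$ exist for infinitely many $k$, then $V(2)_DM$ is infinite.

\begin{lemma}\label{lem:middle}
For $2p-2\leq D\leq2p^2-2$, the group $V(2)_DM$ is infinite if $D\in\mathcal S$, and zero otherwise.
\end{lemma}

\begin{proof}
Suppose first that $2p\leq D\leq2p^2-3$. Then $\bar A_{0,D}=0$ and $\bar B_{k,D}=0$. For $k\geq1$, Lemma~\ref{lem:A} says that $\bar A_{k,D}$ has a basis consisting of the classes of degree $D$ among
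\[
t^{pc}\lambda_2,\qquad t^{pc}u\lambda_2,\qquad t^{pc}\lambda_1\lambda_2,\qquad t^{pc}u\lambda_1\lambda_2.
\]
Their degrees are $2p(p-c)-1$, $2p(p-c)-2$, $2p(p+1-c)-2$ and $2p(p+1-c)-3$. So $\bar A_{k,D}\neq0$ exactly when $D\in\mathcal S$, and in that case $V(2)_DM$ is infinite. If $D\notin\mathcal S$, then $D\leq2p^2-4$, so $\bar B_{k,D+1}=0$ and $V(2)_DM=0$.

For $D=2p^2-2$, the classes $u\lambda_2$ and $t^p\lambda_1\lambda_2$ give $\dim\bar A_{k,D}=2$, while $\dim\bar B_{k,D}=1$. So $\can-\varphi$ has infinite kernel.

For $D=2p-1$, note that $\bar B_{k,2p}=0$. So $t^{-p}$ supports a Tate differential, and its only possible target is $t^{p^2-p}\lambda_2$. By (F) this gives a nonzero small class for each $k\geq1$.

It remains to treat $D=2p-2$. The other Tate classes of degree $2p-1$ are $ut^{-p}$ and $\lambda_1$. Since $\dim\bar B_{k,2p-1}=1$, exactly one of them supports a differential.

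If it is $ut^{-p}$, then the target is an upper class of degree $2p-2$, and (F) gives a nonzero small class. If this happens for infinitely many $k$, we are done. Otherwise $\lambda_1$ supports a differential for all large $k$. Then $\bar A_{k,2p-1}$ is spanned by the small class found above, and both $\can$ and $\varphi$ vanish on it. So $\can-\varphi$ has infinite cokernel in degree $2p-1$, and $V(2)_{2p-2}M$ is again infinite.
\end{proof}

\begin{prop}\label{prop:periodic}
The group $v_2^{-1}V_jM$ has countably infinite dimension for $j\in\mathcal S$. It vanishes for all other $j$, except possibly $j\equiv-2$. In that degree it is generated by the image of $V_{-2}M$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:top}, $V_DM$ injects into $v_2^{-1}V_DM$ for $D\geq2p-2$, and equals it for $D\geq2p-1$. All these groups have countable dimension.

For $2p-2\leq j\leq2p^2-5$ the claim follows from \eqref{eq:low} and Lemma~\ref{lem:middle}. For $j\equiv-2$, we have $V(2)_{2p^2-4}M=0$, so $V_{2p^2-4}M=v_2V_{-2}M$. For $j\equiv-1$ and $j\equiv0$, the groups $V(2)_{2p^2-3}M$ and $V(2)_{2p^2-2}M$ are infinite. Their Bocksteins land in the finite groups $V_{-2}M$ and $V_{-1}M$, so infinitely many classes lift to $V_*M$.

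Next let $j\equiv1$. With $V$ coefficients, $d_{2p}(ut^{-1}\lambda_2)\doteq ut^{p-1}\lambda_1\lambda_2$. By (F) and Lemma~\ref{lem:A}, each $\bar A_{k,2p^2-1}$ with $k\geq1$ contains a nonzero small class that lifts to $V_*A_k$. The corresponding class in $V(2)_{2p^2-1}M$ has a Bockstein in $V_0M=V(2)_0M$, and all components of that Bockstein vanish. Since $\bar B_{k,1}=0$, the Bockstein is zero. So $V_{2p^2-1}M$ is infinite.

Finally let $2\leq j\leq2p-3$. Then $j$ is the degree of $u^et^a\lambda_1$ for some $e\in\{0,1\}$ and $1\leq a\leq p-2$. This class is hit by $d_{2p}$ from negative filtration, so it detects a small class for each $k\geq1$. By \eqref{eq:low}, their lifts span an infinite dimensional subspace of $V_jM$.

Let $z$ be a nonzero element of this subspace. Some component $z_k\in V_jA_k$ has nonzero reduction modulo $v_2$. It is detected by a multiple of $u^et^a\lambda_1$, the only monomial of degree $j$ and filtration at most $2a+e$. So $v_2z_k$ is detected by a multiple of $u^et^{a+1}\mu\lambda_1$. This has filtration less than $2p$, so it is not a boundary by Lemma~\ref{lem:first}(b). Hence $v_2z\neq0$, and $z$ is $v_2$-periodic by Lemma~\ref{lem:top}.
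\end{proof}

\section{The bottom class and $v_2^{-1}\pi_*V(1)$}\label{sec:bottom}
The calculations of the last two sections apply equally to any power of $\psi$. We now use that $\psi$ is a topological generator of $\Z_p$. It produces a differential that is absent from the untwisted calculation in \cite{AuRo}.

\subsection{An extra differential}

\begin{lemma}\label{lem:cycle}
In the Tate spectral sequence for $V_*B_1$, the class $\varphi(\lambda_1)$ is detected by a unit multiple of $ut^{-p}$.
\end{lemma}

\begin{proof}
The group $\pi_{2p-2}(\ell\otimes\ell)$ has a $\Z_p$-basis consisting of $v_1$ and $(\eta_Rv_1-\eta_Lv_1)/p$. It follows that
\[
\pi_{2p-2}Y_k=\Z_p\{v_1\}\big/\big((\psi^{p^k}v_1-v_1)/p\big)\cong\Z/p^k.
\]
So $v_1\cdot1$ is zero in $\pi_*(Y_0/p)$ and nonzero in $\pi_*(Y_1/p)$. Let $\partial\colon V\to\Sigma^{2p-1}\Sph/p$ be the pinch map. The first fact shows that $\partial\lambda_1\doteq1$ in $\pi_0(Y_0/p)$.

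Suppose that $\varphi(\lambda_1)=\can x$ with $x\in V_{2p-1}A_1$. Then $\partial x\in\pi_0(A_1/p)$ is killed by $v_1$, and $\can\partial x\doteq1$. Mapping to $H\F_p^{tC_p}$ shows that the image of $\partial x$ in $\pi_0(Y_1/p)=\F_p$ is nonzero. This contradicts the second fact.

So $\varphi(\lambda_1)$ is not in the image of $\can$, and it must have negative filtration. The only monomial of degree $2p-1$ in negative filtration is $ut^{-p}$.
\end{proof}

\begin{prop}\label{prop:bottom}
We have $v_2\cdot V_{-2}M=0$.
\end{prop}

\begin{proof}
Since $v_2$ acts trivially on $V_*Y_0$, we have $v_2\varphi(\lambda_1)=0$. By Lemma~\ref{lem:cycle}, the class $ut^{-p}\cdot t\mu$ must be a boundary in the Tate spectral sequence for $V_*B_1$.

The possible sources have degree $2p^2+2p-2$ and internal degree less than $2p^2$. They are
\[
t^{1-p-p^2},\qquad ut^{-p}\lambda_2,\qquad ut^{-p^2}\lambda_1.
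\]
The first supports a nonzero $d_{2p}$, and the second would require a $d_2$. Therefore
\[
d_r(ut^{-p^2}\lambda_1)\doteq ut^{-p}\cdot t\mu\neq0,\qquad r=2p^2-2p+2.
\]
The unit $t^p$ survives to $E_{2p^2}$, since it is a $d_{2p}$-cycle and the next internal degree is $2p^2-1$. Multiplying by it gives $d_r(ut^{p-p^2}\lambda_1)\doteq u\cdot t\mu$. By (F), there is a class $y\in V_{2p^2-3}A_1$ that is detected by $u\cdot t\mu$ and has $\can y=0$.

By Lemma~\ref{lem:B}, $\varphi(y)$ vanishes modulo $v_2$. So $\varphi(y)=v_2w$ for some $w\in V_{-1}B_2$. The $\mu$-inverted spectral sequence has no differentials shorter than $d_{2p}$, so its $E_2$-term is faithful to leading terms in filtration at most $3$. There $\varphi(y)$ is detected by $u\cdot t\mu$, and multiplication by $t\mu$ is injective. Hence $w$ is detected by $u$.

Let $\delta$ also denote the map $\Sigma^{-1}B_k\to M$ that comes from the fiber sequence defining $\TC$. By Lemma~\ref{lem:low}, $\delta(w)$ generates $V_{-2}M$. Finally,
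\[
v_2\,\delta(w)=\delta(\varphi y)=\delta(\can y)=0.\qedhere
\]
\end{proof}

Theorem~\ref{thm:M} follows from Propositions~\ref{prop:periodic} and~\ref{prop:bottom}.

\subsection{The homotopy of the telescope}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:onto}]
The Adams--Novikov spectral sequence of $L_{K(2)}V$ collapses. By \cite[\S6.3]{Ra86}, its $E_2$-term is
\[
\F_p[v_2^{\pm1}]\otimes E(\zeta)\otimes\F_p\{1,h_0,h_1,g_0,g_1,h_0g_1\},
\]
where $g_0=\langle h_0,h_0,h_1\rangle$ and $g_1=\langle h_0,h_1,h_1\rangle$. Modulo $2p^2-2$, the class $\zeta$ has degree $-1$, and the six basis elements have degrees
\[
0,\quad 2p-3,\quad 2p(p-1)-1,\quad 2p-4,\quad 2p(p-1)-2,\quad -3.
\]
So all twelve generators have degree in $\mathcal S$, except for $h_0g_1$ in degree $-3$ and $\zeta h_0g_1$ in degree $-4$.

The classes $h_0$, $h_1$, $g_0$ and $g_1$ are defined in the Adams--Novikov $E_2$-term of $V$ itself, in stems less than $4p^2$. In those stems the $E_2$-term vanishes in filtration $2p$ and above, so they are permanent cycles. The class $\zeta$ lifts to $v_2^{-1}\pi_{-1}V$ by Theorem~\ref{thm:LES}, because $v_2^{-1}V_{-2}M=0$.

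The localization map is a ring map, so it is surjective. The sequence of Theorem~\ref{thm:LES} therefore breaks up into short exact sequences
\[
0\to v_2^{-1}V_jM\to v_2^{-1}\pi_jV(1)\to\pi_jL_{K(2)}V(1)\to0.
\]
These are sequences of $\F_p$-vector spaces, since $V$ is a ring in which $p=0$. Both theorems now follow from Theorem~\ref{thm:M}.
\end{proof}

\end{document}
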